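\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\NS}{\mathbb{S}}
\newc\Hcal{\mathcal{H}}
\newcommand{\Gcal}{\mathcal{G}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Almost Ricci-flat fillings and applications to fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We explain how to fill in the cone points of a flat surface times a small flat $2$-torus, at an arbitrarily small cost in Ricci curvature. The filling kills a prescribed circle of the torus and is compatible with finite groups of translations.

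Our main application is that the Ricci analogue of the Fukaya--Yamaguchi conjecture fails even for almost Ricci-flat manifolds. In every dimension $n\geq5$ there are closed almost Ricci-flat manifolds whose fundamental groups are finite and have no abelian subgroup of uniformly bounded index. The earlier counterexamples, due to Bru\`e, Naber and Semola, concern a lower Ricci bound only.

We also show that the corresponding statement about central torsion fails already in dimension $4$, which is optimal. Lastly, we realise every finite nilpotent group of class two, in a dimension that depends only on its number of generators.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Curvature bounds restrict the fundamental group of a manifold of small diameter. The classic example is the theorem of Gromov and Ruh \cite{Gr78,Ru82}, which says that almost flat manifolds are infranil. Fukaya and Yamaguchi \cite{FY92} proved that virtual nilpotency persists under a lower bound on sectional curvature. Kapovitch and Wilking \cite{KW11} obtained a uniform statement for Ricci curvature: there are constants $\varepsilon(n),C(n)>0$ such that, if a closed $n$-manifold satisfies $\diam^2\cdot\Ric\geq-\varepsilon(n)$, its fundamental group has a nilpotent subgroup of index at most $C(n)$.

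Nilmanifolds show that ``nilpotent'' cannot be replaced by ``abelian''. However, their fundamental groups have no torsion. This suggests two refinements, for a given class of closed $n$-manifolds $M$:
\begin{itemize}
\item[(A)] If $\pi_1(M)$ is finite, it has an abelian subgroup of index at most $C(n)$.
\item[(B)] $\pi_1(M)$ has a nilpotent subgroup of index at most $C(n)$ whose torsion lies in its centre.
\end{itemize}
Statement (B) implies (A). For non-negative sectional curvature, (A) is part of a conjecture of Fukaya and Yamaguchi \cite{FY92}. For almost non-negative sectional curvature, (B) was conjectured by Kapovitch, Petrunin and Tuschmann \cite{KPT10}. Such questions were later raised for Ricci curvature; see \cite{KW11,PR18}. Bru\`e, Naber and Semola \cite{BNS} then showed that (A) fails for manifolds of positive Ricci curvature.

This leaves open whether a \emph{two-sided} Ricci bound restores (A) or (B), as a two-sided sectional bound does. A closed manifold is \textbf{almost Ricci-flat} if it has metrics for which $\diam^2\cdot\sup|\Ric|$ is arbitrarily small. These manifolds have been studied in \cite{An92,KL,Lo,Su}. The goal of this article is to prove that both statements fail for them.

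\begin{theorem}\label{thm:finite}
Let $n\geq5$ and $m\geq1$. There is a closed almost Ricci-flat $n$-manifold whose fundamental group has order $m^3$ and has no abelian subgroup of index less than $m$.
\end{theorem}

In fact, for every $\varepsilon>0$ we produce a metric with $|\Ric|\leq\varepsilon$ whose universal cover has diameter at most $1$.

\subsection{Non-central torsion}

In dimensions at most $3$, almost Ricci-flat means almost flat, so (A) and (B) hold. Statement (B) fails in the first remaining dimension and thus, multiplying by tori, in all higher ones:

\begin{theorem}\label{thm:torsion}
For every $m\geq1$ there is a closed almost Ricci-flat $4$-manifold with fundamental group $(\ZZ/m^2\rtimes\ZZ)\times\ZZ$, where $\ZZ$ acts on $\ZZ/m^2$ through multiplication by $1+m$. If $m$ is prime, every subgroup of index less than $m$ has a torsion element outside its centre.
\end{theorem}

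\subsection{Groups of class two}

There is nothing special about the groups in Theorem \ref{thm:finite}:

\begin{theorem}\label{thm:classTwo}
Let $\Gamma$ be a finite nilpotent group of class at most two, generated by $r\geq1$ elements. For every $n\geq5\binom r2+r+4$, there is a closed almost Ricci-flat $n$-manifold with fundamental group $\Gamma$.
\end{theorem}

We do not decide (A) in dimension $4$, nor do we treat groups of higher class. The conjectures for sectional curvature, and the case of exactly Ricci-flat metrics, are not affected by our results.

\subsection{Relation to earlier constructions}

Anderson \cite{An92} produced almost Ricci-flat manifolds by performing surgery on a very short circle in a flat torus, using the Riemannian Schwarzschild metric. We use instead its periodic version, due to Myers \cite{My87} and Korotkin--Nicolai \cite{KN94}. These periodic metrics have already served as fillings in the construction of collapsing, nearly Einstein $4$-manifolds \cite{DC26}. The feature we exploit is that they allow us to kill both generators of a $2$-torus, equivariantly, while line bundles of non-zero degree on the torus still extend.

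The non-commutativity comes from lifting translations to such a line bundle, which yields Mumford's theta group \cite{Mu66}. Zarhin \cite{Za14} and Csik\'os--Pyber--Szab\'o \cite{CPS} used this to produce large non-abelian finite transformation groups. The reduction of groups of class two to Heisenberg groups appears, in that context, in the work of D.~R.~Szab\'o \cite{Sz}.

\subsection{Organisation of the paper}

Section \ref{sec:ARF} collects elementary facts about almost Ricci-flat manifolds. In Section \ref{sec:periodic} we review the periodic Schwarzschild metrics, keeping track of their dependence on the parameter. We turn them into fillings in Section \ref{sec:fillings}.

We then move on to the applications. Theorem \ref{thm:torsion} is proven in Section \ref{sec:torsion}, and Theorems \ref{thm:finite} and \ref{thm:classTwo} in Section \ref{sec:finite}. Appendix \ref{sec:smooth} verifies the smoothness of the periodic metrics.

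\section{Almost Ricci-flat manifolds}\label{sec:ARF}

In this section we fix terminology and recall some standard operations.

\subsection{The definition}

\begin{definition}
Let $\Gamma$ be a finite group acting smoothly, not necessarily effectively, on a closed connected manifold $M$. We say that $M$ is \textbf{$\Gamma$-almost Ricci-flat} if it has $\Gamma$-invariant metrics $g_i$ with $\diam(g_i)^2\cdot\sup|\Ric_{g_i}|\to0$.
\end{definition}

Normalising the diameters to be $1$, we see that this property is preserved by products. If the action is free, the quotient $M/\Gamma$ is almost Ricci-flat.

\subsection{Torus bundles}

Actions on principal bundles are always assumed to commute with the principal action.

\begin{lemma}\label{lem:bundles}
Let $M$ be $\Gamma$-almost Ricci-flat and let $P\to M$ be a $\Gamma$-equivariant principal torus bundle. Then $P$ is $\Gamma$-almost Ricci-flat.
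\end{lemma}
\begin{proof}
By induction it is enough to treat circle bundles. Fix an invariant metric $g$ on $M$ and, by averaging, an invariant connection form $\vartheta$, with curvature $F$. Consider $g_\epsilon:=g+\epsilon^2\vartheta^2$. For $V$ vertical of unit length and $Y,Z$ horizontal, O'Neill's formulas \cite[Chapter 9]{Be87} read
\[
\Ric(V,V)=\frac{\epsilon^2}{4}\sum_{i,j}F_{ij}^2,\qquad
|\Ric(V,Y)|=\frac\epsilon2|d^*F(Y)|,
\]
\[
\Ric(Y,Z)=\Ric_g(Y,Z)-\frac{\epsilon^2}2\langle\iota_YF,\iota_ZF\rangle.
\]
As $\epsilon\to0$, with $g$ fixed, the diameter and $\sup|\Ric|$ converge to those of $g$.
\end{proof}

The long exact sequence of homotopy groups shows:

\begin{lemma}\label{lem:simplyConnected}
Let $P_1,\dots,P_k$ be principal circle bundles over a simply connected manifold $M$. Suppose that there are classes $S_1,\dots,S_k\in\pi_2(M)$ such that $P_i$ has degree $\delta_{ij}$ on $S_j$. Then $P_1\times_M\dots\times_MP_k$ is simply connected.
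\end{lemma}

\subsection{Distance to the boundary}

We will control diameters through the following classical fact. By mean curvature we mean the divergence of the outward unit normal.

\begin{lemma}\label{lem:inradius}
Let $W^n$ be compact and connected, with $\Ric\geq0$ and non-empty boundary of mean curvature at least $H_0>0$. Then every point of $W$ is within distance $(n-1)/H_0$ of $\partial W$.
\end{lemma}
\begin{proof}
A shortest geodesic from $\partial W$ to a given point has no focal points in its interior. Along it, the mean curvature of the parallel hypersurfaces satisfies $H'\geq H^2/(n-1)$, so it blows up no later than at time $(n-1)/H_0$.
\end{proof}

\section{The periodic Schwarzschild metrics}\label{sec:periodic}

We now describe the metrics of \cite{My87,KN94}. They depend on a parameter $a\in(0,1/2]$. Throughout this section, the constants implicit in $O(\cdot)$ are independent of $a$.

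\subsection{Recap: Weyl metrics}

Let $(\rho,\phi,z)$ be cylindrical coordinates on $\RR^3$, and let $U(\rho,z)$ be harmonic on $\{\rho>0\}$. Then the equation
\begin{equation}\label{eq:nu}
d\nu=\rho\,(U_\rho^2-U_z^2)\,d\rho+2\rho\,U_\rho U_z\,dz
\end{equation}
determines a function $\nu(\rho,z)$ up to a constant, and the \textbf{Weyl metric}
\begin{equation}\label{eq:Weyl}
e^{2U}d\tau^2+e^{-2U}\left(e^{2\nu}(d\rho^2+dz^2)+\rho^2d\phi^2\right)
\end{equation}
is Ricci-flat. See \cite[Section 20.2]{SKMHH}; the sign of $d\tau^2$ plays no role in these equations.

\subsection{The periodic potential}

Write $r_j:=\sqrt{\rho^2+(z-j)^2}$ and consider
\[
\Gcal:=c-\frac1{2r_0}-\frac12\sum_{j\in\ZZ\setminus\{0\}}\left(\frac1{r_j}-\frac1{|j|}\right).
\]
This function is harmonic away from the integer points of the axis. It is even and $1$-periodic in $z$. For a suitable constant $c$, which we now fix, its Fourier expansion is
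\begin{equation}\label{eq:Fourier}
\Gcal=\log\rho-2\sum_{j\geq1}K_0(2\pi j\rho)\cos(2\pi jz),
\end{equation}
where $K_0$ is the modified Bessel function; see for instance \cite[Section 3]{GW00}. We set
\[
U(\rho,z):=\int_{-a/2}^{a/2}\Gcal(\rho,z-s)\,ds.
\]
It is harmonic away from the \textbf{rods} $\{\rho=0,\ |z-j|\leq a/2\}$, $j\in\ZZ$.

Near a point of the axis outside the rods, $U$ is a smooth function of $(\rho^2,z)$. By \eqref{eq:nu} so is $\nu$, and $\nu$ is constant on each gap between rods. We normalise $\nu(0,1/2)=0$. The reflections $z\mapsto-z$ and $z\mapsto1-z$ preserve $d\nu$ and have fixed points, so they preserve $\nu$. It follows that $\nu$ is $1$-periodic and vanishes on every gap. In particular, \eqref{eq:Weyl} extends smoothly over the gaps.

\subsection{Behaviour at infinity}

\begin{lemma}\label{lem:asymptotics}
There are constants $\nu_a=O(a^2)$ such that, on $\{\rho\geq1\}$,
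\[
U=a\log\rho+E_1,\qquad \nu=a^2\log\rho+\nu_a+E_2,
\]
where $E_1$, $E_2$ and their derivatives of order at most two are $O(e^{-\rho})$.
\end{lemma}
\begin{proof}
The function $K_0(s)$ and its derivatives are $O(e^{-s})$ for $s\geq1$. By \eqref{eq:Fourier}, $E_1$ and each of its derivatives are then $O(ae^{-2\rho})$. Substituting in \eqref{eq:nu}, the coefficients of $d(\nu-a^2\log\rho)$ and their derivatives are $O(a^2\rho e^{-2\rho})$. Hence $\nu-a^2\log\rho$ tends to a constant $\nu_a$ as $\rho\to\infty$, with error $O(a^2e^{-\rho})$.

The segment $\{0\leq\rho\leq1,\ z=1/2\}$ is at distance at least $1/4$ from the rods, so $|dU|=O(a)$ on it. Integrating \eqref{eq:nu} along it gives $\nu(1,1/2)=O(a^2)$, and therefore $\nu_a=O(a^2)$.
\end{proof}

\subsection{Behaviour along the rods}

Let $\mathcal E_j\subset\RR^3$ be the open solid ellipsoid of revolution whose foci are the endpoints of the $j$-th rod and whose major semi-axis is $3a/4$. It is contained in $\{\rho<1,\ |z-j|<1/2\}$.

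\begin{proposition}[\cite{My87,KN94}]\label{prop:smooth}
There are constants $h_a=O(a)$ with the following property. Set
\[
\tau=4\pi a\,e^{-2h_a}\,t,\qquad t\in\RR/\ZZ.
\]
Then \eqref{eq:Weyl} extends to a smooth Ricci-flat metric $g_a$ on the manifold $N_a$ obtained from $\RR/\ZZ\times\RR^3$ by replacing each $\RR/\ZZ\times\mathcal E_j$ with $\DD^2\times\NS^2$. Translations in $t$, which rotate $\DD^2$, and integer translations in $z$ act by isometries.
\end{proposition}

Since the estimate on the period matters to us, we give a proof in Appendix \ref{sec:smooth}.

\section{Fillings}\label{sec:fillings}

We now present the main construction. Seen from very far away, $g_a$ looks like a flat cone times a flat torus. Varying $a$ and the scale, we can match many such products.

\subsection{The topological model}

Let $T=\RR^2/\ZZ^2$, let $C\subset T$ be a circle subgroup, and let $m\geq1$. The subgroup $\widehat C:=\{v\in T\mid mv\in C\}$ consists of $m$ parallel circles. Let $D$ be the closed disc of radius $2$, with polar coordinates $(r,\phi)$.

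\begin{definition}
Remove from $D\times T$ a $\widehat C$-invariant tubular neighbourhood of $\{0\}\times\widehat C$. Each of the $m$ new boundary components is a principal $C$-bundle over $\NS^2$; glue in the associated disc bundle $\DD^2\times\NS^2$. The result is the \textbf{filling} $W(C,m)$.
\end{definition}

The group $\widehat C$ acts on $W(C,m)$. The action is free, except on the spheres $\{0\}\times\NS^2$, whose points have stabiliser $C$. By van Kampen's theorem, replacing a copy of $D\times T$ in a $4$-manifold by $W(C,m)$ quotients the fundamental group by the normal closure of $[C]$.

\subsection{The metrics}

Given a translation-invariant metric on $T$, we call the length $\ell$ of $C$ its \textbf{length}. The length $b$ of the quotient circle $T/\widehat C$ is its \textbf{breadth}.

\begin{proposition}\label{prop:filling}
Fix $C$, $m$ and $\theta\in(0,1]$. Let $\gamma_i$ be translation-invariant metrics on $T$, with lengths $\ell_i$ and breadths $b_i\to0$. Suppose that there are positive numbers $a_i\to0$ such that
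\begin{equation}\label{eq:matching}
b_i^{\,a_i^2}\longrightarrow\theta,\qquad
\frac{4\pi\theta\,a_i\,b_i^{\,1-2a_i}}{\ell_i}\longrightarrow1.
\end{equation}
Then, for $i$ large, there are $\widehat C$-invariant metrics $g_i$ on $W(C,m)$ such that:
\begin{itemize}
\item $g_i=dr^2+\theta^2r^2d\phi^2+\gamma_i$ near the boundary.
\item $\sup|\Ric_{g_i}|\to0$.
\item Every point is within distance $8$ of the boundary.
\end{itemize}
\end{proposition}
\begin{proof}
We drop the index $i$. Choose linear coordinates $(t,z)$ on the universal cover of $T$ in which $C=\{z=0\}$ and $\gamma=\ell^2dt^2+b^2dz^2$. The lattice is then generated by $(1,0)$ and $(\sigma,m)$, for some $\sigma\in\RR$, and $\widehat C=\{z\in\ZZ\}$.

Quotient $N_a$ by the isometry $(t,z)\mapsto(t+\sigma,z+m)$ and set $r:=b\rho$. For $b<1$ the ellipsoids lie in $\{r<1\}$. By the uniqueness of invariant tubular neighbourhoods, $\{r\leq2\}$ is equivariantly diffeomorphic to $W(C,m)$, by a map that is the identity near the boundary.

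Consider the Ricci-flat metric $\widehat g:=(\theta b^{1-a})^2g_a$. By Lemma \ref{lem:asymptotics}, on $\{1\leq r\leq2\}$ it reads
\[
\widehat g=e^{2f_1}\ell^2dt^2+e^{2f_2}(dr^2+b^2dz^2)+e^{2f_3}\theta^2r^2d\phi^2,
\]
where
\begin{align*}
f_1&=\log\frac{4\pi\theta ab^{1-2a}}{\ell}-2h_a+a\log r+E_1,\\
f_2&=\log\big(\theta b^{-a^2}\big)+\nu_a+(a^2-a)\log r+E_2-E_1,\\
f_3&=-a\log r-E_1.
\end{align*}
We work in the local coordinates $(r,\phi,\ell t,bz)$. In them, the flat metric $g^0:=dr^2+\theta^2r^2d\phi^2+\gamma$ has coefficients independent of $i$. The functions $E_1$, $E_2$ and their derivatives of order at most two are $O(b^{-2}e^{-1/b})$. Together with \eqref{eq:matching}, this shows that $f_1,f_2,f_3\to0$ uniformly in $C^2$.

Fix a cut-off function $\chi(r)$, equal to $1$ near $\{r\leq1\}$ and to $0$ near $\{r=2\}$, and define
\[
g:=\chi\widehat g+(1-\chi)g^0.
\]
This metric is $\widehat C$-invariant and it is Ricci-flat on $\{r\leq1\}$. On $\{1\leq r\leq2\}$ its coefficients converge to those of $g^0$ in $C^2$, so its whole curvature tensor tends to zero there. This proves the first two properties.

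The mean curvature of $\{r=1\}$ tends to its value for $g^0$, which is $1$. For $i$ large it is at least $1/2$, so Lemma \ref{lem:inradius} puts every point of $\{r\leq1\}$ within distance $6$ of $\{r=1\}$. Radial segments in $\{1\leq r\leq2\}$ have length at most $2$, proving the third property.
\end{proof}

\begin{remark}
For $\theta<1$, Conditions \eqref{eq:matching} force $\ell_i/b_i\to\infty$. The circle being killed is then the \emph{long} one, in contrast with the surgery of \cite{An92}. It becomes short only deep inside the filling.
\end{remark}

\section{Non-central torsion in dimension four}\label{sec:torsion}

Our first application uses a single filling, inserted in a nilmanifold.

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
Let $(x,y)$ be the standard coordinates on $T$, and $e_1,e_2$ the standard basis of $\pi_1(T)$. Let $N$ be the quotient of $\RR^2\times T$ by
\[
(s,u,x,y)\mapsto(s+10,u,x,y),\qquad (s,u,x,y)\mapsto(s,u+10,x,y-x).
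\]
Then $\pi_1(N)=(\ZZ^2\rtimes\ZZ)\times\ZZ$, with monodromy $e_1\mapsto e_1-e_2$, $e_2\mapsto e_2$. Let $C\subset T$ be the circle subgroup in the primitive class $me_1+e_2$. We obtain $M$ from $N$ by replacing $\{s^2+u^2\leq4\}\times T$ with $W(C,1)$.

The normal closure of $[C]$ is the subgroup of $\ZZ^2$ spanned by $me_1+e_2$ and $me_2$. The quotient of $\ZZ^2$ by it is cyclic of order $m^2$, generated by $e_1$. In it, $e_2=-me_1$, so the monodromy is multiplication by $1+m$. This identifies $\pi_1(M)$.

Choose a smooth function $f(u)$ that vanishes on $[-3,3]$ and satisfies $f(u+10)=f(u)+1$. For $\delta,\epsilon\in(0,1]$, the metric
\[
ds^2+du^2+\delta^2\left(dx^2+\epsilon^2(dy+f(u)dx)^2\right)
\]
descends to $N$. In the local coordinates $x'=\delta x$, $y'=\delta\epsilon y$, with $|u|\leq6$, it equals $ds^2+du^2+dx'^2+(dy'+\epsilon f\,dx')^2$. Its curvature is thus $O(\epsilon)$, uniformly in $\delta$. Over $\{s^2+u^2\leq4\}$ it is a flat product.

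Fix $\epsilon$. The ratio $c:=\ell/b$ between the length and the breadth of the fibre over this disc does not depend on $\delta$. For $a>0$ small, choose $\delta$ so that $b=(4\pi a/c)^{1/(2a)}$. Then $4\pi ab^{1-2a}=\ell$ and, as $a\to0$, we have $b\to0$ and $b^{a^2}=(4\pi a/c)^{a/2}\to1$. Proposition \ref{prop:filling} applies with $\theta=1$. It yields metrics on $M$ with $|\Ric|=O(\epsilon)$ and diameter bounded independently of $\epsilon$. Hence $M$ is almost Ricci-flat.

Lastly, let $m$ be prime. Write $\alpha$ for the generator of $\ZZ/m^2$ and $\beta$ for the generator of $\ZZ$ acting on it. A subgroup of index less than $m$ contains $\alpha^i$ and $\beta^j$ for some $0<i,j<m$. The element $\alpha^i$ is torsion, and $[\beta^j,\alpha^i]=\alpha^{ijm}\neq1$.
\end{proof}

\section{Finite fundamental groups}\label{sec:finite}

We first build simply connected almost Ricci-flat $4$-manifolds with an action of $(\ZZ/m)^2$ (Subsection \ref{ssec:X}). We then lift the action to circle bundles, where it stops being commutative (Subsection \ref{ssec:theta}). The two remaining theorems follow by passing to quotients.

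\subsection{A family of $4$-manifolds}\label{ssec:X}

Fix $m,k\geq1$. Let $B\cong\NS^2$ be the double of a Euclidean equilateral triangle. It is flat, with three cone points $p_1,p_2,p_3$ of angle $2\pi/3$. Choose distinct smooth points $q_0,\dots,q_k\in B$. We scale $B$ so that the discs of radius $3$ around all these points are embedded and pairwise disjoint.

Consider the circles $C_1:=\{y=0\}$ and $C_2:=\{x=0\}$ in $T$. Let $G_m\cong(\ZZ/m)^2$ be the $m$-torsion subgroup of $T$. It is contained in both $\widehat C_1$ and $\widehat C_2$.

\begin{definition}
The manifold $X_{m,k}$ is obtained from $B\times T$ by inserting $W(C_1,m)$ over the disc of radius $2$ around each $p_i$, and $W(C_2,m)$ over the disc of radius $2$ around each $q_j$.
\end{definition}

\begin{proposition}\label{prop:X}
The closed $4$-manifold $X_{m,k}$ is simply connected and $G_m$-almost Ricci-flat. The stabiliser of any point is contained in $G_m\cap C_1$ or in $G_m\cap C_2$.
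\end{proposition}
\begin{proof}
The classes $[C_1]$ and $[C_2]$ generate $\pi_1(B\times T)$, so $X_{m,k}$ is simply connected. The stabilisers were described in Section \ref{sec:fillings}.

For $a>0$ small, set
\[
b:=3^{-1/a^2},\qquad L_1:=\frac{4\pi a}{3}\,b^{1-2a},\qquad L_2:=mb,
\]
and endow $T$ with $L_1^2dx^2+L_2^2dy^2$. Both $L_1$ and $L_2$ tend to zero with $a$.

With respect to $C_1$, this metric has length $L_1$ and breadth $b$. Conditions \eqref{eq:matching} hold, as equalities, with $\theta=1/3$. This is the cone angle at the points $p_i$.

With respect to $C_2$, it has length $\ell'=L_2$ and breadth $b'=L_1/m$. We define
\[
a':=\frac{\ell'}{4\pi b'}=\frac{3m^2}{16\pi^2a}\,9^{-1/a}.
\]
For $a$ small we have $b\leq b'<1$. Therefore $|a'\log b'|\leq a'a^{-2}\log3\to0$. It follows that
\[
(b')^{a'^2}\longrightarrow1,\qquad \frac{4\pi a'(b')^{1-2a'}}{\ell'}=(b')^{-2a'}\longrightarrow1.
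\]
These are Conditions \eqref{eq:matching} with $\theta=1$, as required at the points $q_j$.

We use the flat product metric outside the fillings and Proposition \ref{prop:filling} inside them. The resulting metrics are $G_m$-invariant. As $a\to0$ their diameter stays bounded and their Ricci curvature tends uniformly to zero.
\end{proof}

\subsection{Lifting the action}\label{ssec:theta}

\subsubsection{The theta group}

Regard $\NS^1$ as the unit complex numbers and write $\zeta:=e^{2\pi i/m}$. Consider the following automorphisms of the trivial bundle $\RR^2\times\NS^1$:
\[
\xi(x,y,w):=\left(x+\tfrac1m,\,y,\,w\right),\qquad
\eta(x,y,w):=\left(x,\,y+\tfrac1m,\,e^{-2\pi ix}w\right).
\]
They satisfy $\xi\eta=\zeta\,\eta\xi$, so $\xi^m$ and $\eta^m$ commute with both of them. The quotient by $\langle\xi^m,\eta^m\rangle$ is a principal circle bundle $Q\to T$. The automorphisms of $Q$ induced by $\xi$, $\eta$ and $\NS^1$ generate the \textbf{theta group} $\Hcal_m$. It is a central extension
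\[
1\longrightarrow\NS^1\longrightarrow\Hcal_m\longrightarrow G_m\longrightarrow1,
\qquad \xi^m=\eta^m=1,\quad[\xi,\eta]=\zeta.
\]

\subsubsection{Extension over the fillings}

\begin{proposition}\label{prop:lift}
There are classes $S_1,\dots,S_k\in\pi_2(X_{m,k})$ with the following property. For every $e\in\ZZ^k$, there is a principal circle bundle $P_e\to X_{m,k}$ such that:
\begin{itemize}
\item $\Hcal_m$ acts on $P_e$, lifting the action of $G_m$, and $\NS^1\subset\Hcal_m$ acts by the principal action.
\item $P_e$ has degree $e_j$ on $S_j$.
\end{itemize}
\end{proposition}
\begin{proof}
The complement of the pieces $\DD^2\times\NS^2$ is a subset of $B\times T$. Over it, we let $P_e$ be the pullback of $Q$. We must extend this bundle equivariantly.

Over the strip $\{|x|<1/(2m)\}$, the function $w_2:=e^{2\pi imxy}w$ is $\eta$-invariant, so it trivialises $Q$. Set $e_0:=0$ and consider the piece $\DD^2\times\NS^2$ that replaces a neighbourhood of $\{q_j\}\times C_2$. Let $v$ be the complex coordinate of $\DD^2$, so that $v=e^{2\pi iy}$ on the boundary. We attach the trivial bundle over this piece, with fibre coordinate $w'$, by the rule $w_2=v^{e_j}w'$. The stabiliser of the piece in $\Hcal_m$ is $\langle\eta\rangle\times\NS^1$. Its action extends, since along the boundary $\eta$ is given by
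\[
(v,w')\longmapsto(\zeta v,\zeta^{-e_j}w').
\]
We transport this extension to the other $m-1$ pieces over $q_j$ using the powers of $\xi$.

Over the points $p_i$ we proceed identically. There we use the $\xi$-invariant trivialisation $w$ over $\{|y|<1/(2m)\}$ and the rule $w=w'$.

Join $q_0$ to $q_j$ by an arc avoiding the other discs. Its product with $C_2$, truncated at both ends, is an annulus. We cap it off with two discs $\DD^2\times\{\mathrm{pt}\}$ to obtain a sphere $S_j$. The bundle $P_e$ is trivialised by $w_2$ over the annulus and by $w'$ over the caps. For the appropriate orientation of $S_j$, its degree is thus $e_j-e_0=e_j$.
\end{proof}

Write $P_j$ for the bundle associated to the $j$-th standard basis vector of $\ZZ^k$, and $P_0$ for the one associated to $0$. Define $\Lambda_j:=P_j\otimes P_0^{-1}$. The subgroup $\NS^1\subset\Hcal_m$ acts trivially on $\Lambda_j$, so it is a $G_m$-equivariant bundle. It has degree $\delta_{ij}$ on $S_i$.

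\subsection{Groups of order $m^3$}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $\omega:=e^{2\pi i/m^2}$. Let $\Gamma\subset\Hcal_m$ be generated by $\alpha:=\omega\xi$ and $\beta:=\omega\eta$. These satisfy
\[
\alpha^m=\beta^m=[\alpha,\beta]=\zeta.
\]
Every element of $\Gamma$ can be written uniquely as $\alpha^i\beta^j\zeta^l$ with $0\leq i,j,l<m$. Thus $\Gamma$ is a central extension of $G_m$ by $\langle\zeta\rangle$, of order $m^3$. The commutator induces a non-degenerate pairing on $G_m$. The image in $G_m$ of an abelian subgroup is contained in its own annihilator, so it has order at most $m$. Hence abelian subgroups of $\Gamma$ have index at least $m$.

Take $k=n-4$ and $X=X_{m,k}$. We claim that $\Gamma$ acts freely on $P_1$. Suppose that $\gamma\neq1$ fixes a point. By Proposition \ref{prop:X}, $\gamma$ lies in the preimage of $G_m\cap C_1$ or of $G_m\cap C_2$. These preimages are the cyclic groups $\langle\alpha\rangle$ and $\langle\beta\rangle$, of order $m^2$. Some power of $\gamma$ has prime order, which divides $m$. That power therefore lies in $\langle\zeta\rangle$. This is a contradiction, since the principal action is free.

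Consider now the $n$-manifold
\[
P:=P_1\times_X\Lambda_2\times_X\dots\times_X\Lambda_k.
\]
It is simply connected by Lemma \ref{lem:simplyConnected}. It is $\Gamma$-almost Ricci-flat by Proposition \ref{prop:X} and Lemma \ref{lem:bundles}. The action of $\Gamma$ is free because it is free on $P_1$. Then $P/\Gamma$ is the desired manifold.
\end{proof}

\subsection{Arbitrary groups of class two}

\begin{proof}[Proof of Theorem \ref{thm:classTwo}]
Write $Z:=[\Gamma,\Gamma]$ and $A:=\Gamma/Z=\bigoplus_{i=1}^r\ZZ/m_i$. Lift the standard generators of $A$ to elements $\gamma_i\in\Gamma$. The group $Z$ is central, and it is generated by the $s:=\binom r2$ commutators $[\gamma_i,\gamma_j]$, $i<j$. Since the commutator is bilinear, the order of $[\gamma_i,\gamma_j]$ divides $m_{ij}:=\gcd(m_i,m_j)$.

For $i<j$, let $A\to G_{m_{ij}}$ send the $i$-th generator to $(1/m_{ij},0)$, the $j$-th to $(0,1/m_{ij})$, and the others to zero. Through these maps, $A$ acts on
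\[
Y:=\prod_{i<j}X_{m_{ij},1}.
\]
By Proposition \ref{prop:X}, $Y$ is simply connected and $A$-almost Ricci-flat.

Let $\chi:Z\to\NS^1$ be a character. We claim that there is a $\Gamma$-equivariant circle bundle $E_\chi\to Y$ on which $Z$ acts through $\chi$. Write $\chi([\gamma_i,\gamma_j])=\exp(2\pi\sqrt{-1}\,c_{ij}/m_{ij})$ with $c_{ij}\in\ZZ$, and let $E_\chi$ be the tensor product of the bundles $P_0^{\otimes c_{ij}}$ pulled back from the factors of $Y$.

Pull back the extension $\prod\Hcal_{m_{ij}}$ to $A$, and push it out along $(w_{ij})\mapsto\prod w_{ij}^{c_{ij}}$. This gives a central extension of $A$ by $\NS^1$ acting on $E_\chi$, with commutator pairing $\chi\circ[\cdot,\cdot]$. The pushout of $\Gamma$ along $\chi$ has the same pairing. The difference of the two extensions is abelian, so it splits, because $\NS^1$ is divisible. They are thus isomorphic, proving the claim.

Choose $s$ characters of $Z$ with trivial common kernel, and take the corresponding bundles $E_\chi$. Choose also $r$ characters of $A$ with trivial common kernel, and take trivial circle bundles on which $\Gamma$ acts through them. Set $k:=n-4s-4$, so that $k\geq s+r$. Adding $k-s-r$ trivial bundles with trivial action on the fibre, we obtain equivariant circle bundles $E_1,\dots,E_k$ over $Y$. The action of $\Gamma$ on their fibre product is free. Indeed, an element with a fixed point is annihilated by the chosen characters of $A$, so it lies in $Z$, and it is then annihilated by the chosen characters of $Z$.

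Let $\Gamma$ act trivially on $X_{1,k}$ and on its bundles $\Lambda_1,\dots,\Lambda_k$. Let $P\to Y\times X_{1,k}$ be the fibre product of the bundles $E_j\otimes\Lambda_j$. It has dimension $4s+4+k=n$. The action of $\Gamma$ is free, since it is free over each slice $Y\times\{\mathrm{pt}\}$. Lemma \ref{lem:simplyConnected}, applied to the spheres $\{\mathrm{pt}\}\times S_j$, shows that $P$ is simply connected. It is $\Gamma$-almost Ricci-flat by Lemma \ref{lem:bundles}. We conclude by taking $P/\Gamma$.
\end{proof}

\appendix

\section{Smoothness along the rods}\label{sec:smooth}

Near each rod, the periodic metric is a distorted black hole in the sense of Geroch and Hartle \cite{GH82}. We spell out the Riemannian version of their computation.

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
By periodicity it suffices to work in $\mathcal E_0$. Set $\mu:=a/2$ and introduce coordinates $u\geq0$, $v\in[0,\pi]$ by
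\[
z+i\rho=\mu\cosh(u+iv).
\]
Write $c_1:=\cosh u\in[1,3/2)$ and $c_2:=\cos v\in[-1,1]$. Then $z=\mu c_1c_2$ and $s:=\rho^2=\mu^2(c_1^2-1)(1-c_2^2)$. The rod is $\{c_1=1\}$. We regard $(u,\psi:=2\pi t)$ as polar coordinates on a disc and $(v,\phi)$ as spherical coordinates on $\NS^2$. Smooth functions of $(c_1,c_2)$ are then smooth on $\DD^2\times\NS^2$.

The term $-1/(2r_0)$ of $\Gcal$ contributes to $U$ the Schwarzschild potential $U_0$. It and its solution $\nu_0$ of \eqref{eq:nu} are given by
\[
e^{2U_0}=\frac{c_1-1}{c_1+1},\qquad e^{2\nu_0}=\frac{c_1^2-1}{c_1^2-c_2^2}.
\]
The remainder $h:=U-U_0$ is harmonic on $\{|z|<3/4\}$ and even in $z$. It is therefore a smooth function $H(s,z)$. We define $h_a:=H(0,\pm\mu)$. This is the integral of a bounded function over an interval of length $a$, so $h_a=O(a)$.

Let $\kappa:=\nu-\nu_0$. With $\varsigma:=z+i\rho$, Equation \eqref{eq:nu} reads $d\nu=\operatorname{Re}(4i\rho\,U_\varsigma^2\,d\varsigma)$. Moreover, $(U_0)_\varsigma\,d\varsigma=(du+i\,dv)/(2\sinh u)$. Expanding the square, we find
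\[
d\kappa=4\mu^2(1-c_2^2)H_s\,dc_1+2\mu H_z\,dc_2
+\tfrac12\left(4sH_s^2-H_z^2\right)ds+4sH_sH_z\,dz.
\]
Hence $\kappa$ is a smooth function of $(c_1,c_2)$, up to the boundary. It vanishes on $\{c_2=\pm1\}$, because $\nu$ and $\nu_0$ vanish on the gaps. Along $\{c_1=1\}$ we have $d\kappa=2\,dh$, so $\kappa=2(h-h_a)$ there.

Since $\tau=4\mu e^{-2h_a}\psi$, the metric \eqref{eq:Weyl} becomes
\[
\mu^2(c_1+1)^2e^{2\kappa-2h}\left(du^2+F_1\sinh^2u\,d\psi^2+dv^2+F_2\sin^2v\,d\phi^2\right),
\]
where
\[
F_1=\frac{16\,e^{4(h-h_a)-2\kappa}}{(c_1+1)^4},\qquad F_2=e^{-2\kappa}.
\]
We have $F_1=1$ on $\{c_1=1\}$ and $F_2=1$ on $\{c_2=\pm1\}$. Therefore $F_1-1$ is a smooth multiple of $\sinh^2u$, and $F_2-1$ is a smooth multiple of $\sin^2v$. The $1$-forms $\sinh^2u\,d\psi$ and $\sin^2v\,d\phi$ are smooth and vanish on the respective axes.

It follows that the expression in parentheses is smooth and positive definite on $\DD^2\times\NS^2$: it differs from the product of the hyperbolic and round metrics by smooth multiples of the squares of these two forms. The extended metric is Ricci-flat by continuity, and its symmetries are clear from the construction.
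\end{proof}

\end{document}
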